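\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bdry}{\partial_\infty}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\acts}{\curvearrowright}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\AC}{AC}
\numberwithin{equation}{section}

\begin{document}

\title[Quasi-M\"obius actions and minimal conformal dimension]{Rigidity for quasi-M\"obius actions on spheres of minimal conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

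\begin{abstract}
Bonk and Kleiner showed that an expanding quasi-M\"obius action on an Ahlfors $n$-regular space of topological dimension $n$ is conjugate to a M\"obius action. Kinneberg extended this to fractal $n$-spheres that satisfy a sharp discrete length inequality. We prove that, for $n\geq 2$ and actions without a global fixed point, it suffices that the sphere have Ahlfors regular conformal dimension $n$. This infimum is not assumed to be attained. In particular, a hyperbolic group with boundary $\Sp^n$ acts geometrically on $\Hy^{n+1}$ if and only if its boundary has conformal dimension $n$. We also strengthen Kinneberg's entropy rigidity theorem and answer his two questions about it.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $M$ be a closed Riemannian manifold of dimension $n+1\geq 3$ with sectional curvature at most $-1$. The volume entropy of $M$ is at least $n$, with equality only in constant curvature; see Hamenst\"adt \cite{Ham90} for rigidity theorems of this type. The entropy is also the Hausdorff dimension of a natural metric on the ideal boundary of the universal cover, which is a topological $n$-sphere. Real hyperbolic geometry can thus be recognized by a boundary metric of the least possible dimension. This paper shows that it can already be recognized by a sequence of metrics whose dimensions tend to that value.

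\subsection{Rigidity from an extremal metric}

The basic result in the metric setting is the following.

\begin{theorem}[Bonk--Kleiner \cite{BK02}]\label{BK}
Let $Z$ be compact, Ahlfors $n$-regular, and of topological dimension $n\geq 1$. Every uniformly quasi-M\"obius action on $Z$ that is cocompact on triples is quasisymmetrically conjugate to a M\"obius action on $\Sp^n$.
\end{theorem}

Kinneberg found a condition under which a fractal sphere can be ``de-snowflaked'' so that this theorem applies. A \emph{$\delta$-path of length $l$} is a chain $x_0,\dots,x_l$ with steps of size at most $\delta$.

\begin{theorem}[Kinneberg \cite{Kin15}]\label{Kin}
Let $0<\e\leq 1$, and let $(Z,d)$ be Ahlfors $n/\e$-regular and homeomorphic to $\Sp^n$. Suppose that $\Gamma\acts Z$ is strongly quasi-M\"obius and cocompact on triples, and that all $\delta$-paths from $x$ to $y$ have length at least $c\,(d(x,y)/\delta)^{1/\e}$. Then $(Z,d^{1/\e})$ is bi-Lipschitz equivalent to $\Sp^n$. For $n\geq 2$, the equivalence can be chosen to conjugate $\Gamma$ to a M\"obius action.
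\end{theorem}

Sardar \cite{Sar26} recently gave a version for quasisymmetric actions that are cocompact on pairs, under the same length inequality. Kinneberg asked which weaker conditions still force $Z$ to be quasisymmetrically equivalent to $\Sp^n$.

There is an obvious necessary condition. Let $\Cdim Z$ denote the \emph{(Ahlfors regular) conformal dimension}: the infimum of the dimensions of the Ahlfors regular spaces quasisymmetrically equivalent to $Z$. A quasisymmetric $n$-sphere has $\Cdim Z=n$. To use Theorem \ref{BK} for the converse, one must know that the infimum is attained, and for boundaries of hyperbolic groups it often is not \cite{BK05,CM22}.

This difficulty has been overcome in low dimensions. Mackay \cite{Mac10} proved that a connected boundary without local cut points has conformal dimension greater than $1$, and Carrasco and Mackay \cite{CM22} characterized the hyperbolic groups without $2$-torsion that have conformal dimension $1$. For boundaries homeomorphic to $\Sp^2$, a recent preprint of OpenAI \cite{OAI26} proves Cannon's conjecture, so that no metric hypothesis is needed. For $n\geq3$ a metric hypothesis is needed, as complex hyperbolic lattices and the examples of Gromov and Thurston \cite{GT87} show.

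\subsection{Rigidity without an extremal metric}

Our main result is that the necessary condition is sufficient in every dimension $n\geq2$.

\begin{theorem}\label{mainthm}
Let $n\geq 2$, and let $Z$ be a metric space homeomorphic to $\Sp^n$. Suppose that $\Gamma\acts Z$ is uniformly quasi-M\"obius, is cocompact on triples, and has no global fixed point. Then the action is quasisymmetrically conjugate to a M\"obius action on $\Sp^n$ if and only if $\Cdim Z=n$.
\end{theorem}

\begin{remark}\label{jordan}
In contrast with Theorem \ref{Kin}, global fixed points must be excluded here. Let $N\neq0$ be a nilpotent $n\times n$ matrix. The group $\R^n\rtimes_{I+N}\R$ acts on its boundary sphere by uniformly quasi-M\"obius maps, cocompactly on triples. This sphere has conformal dimension $n$, because $I+N$ has conjugates arbitrarily close to $I$. However, the group is not quasi-isometric to $\Hy^{n+1}$ \cite{Xie14}.
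\end{remark}

We deduce Theorem \ref{mainthm} from a statement about hyperbolic groups in which the boundary is not assumed to be a sphere. Throughout, $\dim$ means topological dimension.

\begin{theorem}\label{groups}
Let $\Gamma$ be a hyperbolic group with $\Cdim\bdry\Gamma=\dim\bdry\Gamma=n\geq2$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\Gamma$ acts geometrically on $\Hy^{n+1}$;
\item[(ii)] $\bdry\Gamma$ is homeomorphic to $\Sp^n$;
\item[(iii)] $\bdry\Gamma$ is connected, and none of its connected open subsets is separated by a relatively closed set of dimension at most $n-2$;
\item[(iv)] every porous subset of $\bdry\Gamma$ has topological dimension less than $n$.
\end{enumerate}
\end{theorem}

\begin{remark}
Condition (iii) holds whenever the boundary is connected and topologically homogeneous \cite{KV11}. Hence Pontryagin sphere boundaries have conformal dimension strictly greater than $2$, and $n$-dimensional Menger boundaries have conformal dimension strictly greater than $n$. Likewise, the boundary of a Gromov--Thurston $(n+1)$-manifold group has conformal dimension greater than $n$. Their pinching constants approach $1$, so for $n\geq3$ there is no gap depending only on $n$. Conditions (i)--(iv) are not automatic: consider the free product of a uniform lattice with $\Z$ \cite{CM22}.
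\end{remark}

For strongly quasi-M\"obius actions we recover the bi-Lipschitz conclusion of Theorem \ref{Kin}, without assuming the length inequality at its critical exponent.

\begin{theorem}\label{snow}
Let $n\geq2$ and $0<\e\leq1$, and let $(Z,d)$ be compact and Ahlfors $n/\e$-regular. Let $\Gamma\acts Z$ be strongly quasi-M\"obius and cocompact on triples. Assume that for each $0<s<1/\e$ there is $c_s>0$ such that
\begin{equation}\label{length}
\text{all $\delta$-paths from $x$ to $y$ have length at least } c_s\,(d(x,y)/\delta)^s .
\end{equation}
Assume also that either
\begin{enumerate}
\item[(a)] $Z$ is homeomorphic to $\Sp^n$ and $\Gamma$ has no global fixed point, or
\item[(b)] $\dim Z=n$ and the action is properly discontinuous on triples.
\end{enumerate}
Then there is a homeomorphism $f\colon Z\to\Sp^n$, with $|f(x)-f(y)|$ comparable to $d(x,y)^{1/\e}$, that conjugates $\Gamma$ to a M\"obius action.
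\end{theorem}

This has a consequence in coarse geometry. Let $e(\Gamma)$ be the exponential growth rate of an orbit, and let $\AC_u(\kappa)$ be the asymptotic upper curvature bound of Bonk and Foertsch \cite{BF06}; both are recalled in Section \ref{coarse}.

\begin{theorem}\label{entropy}
Let $\Gamma$ act quasi-convex geometrically on a proper, geodesic, Gromov hyperbolic space, with limit set $\Lambda(\Gamma)$ of topological dimension $n\geq2$. Suppose that an orbit $\Gamma p$ is $\AC_u(\kappa)$ for every $\kappa\in(-1,0)$. Then $e(\Gamma)\geq n$. Equality holds if and only if some rough isometry $\Hy^{n+1}\to\Gamma p$ is roughly equivariant for a geometric action of $\Gamma$ on $\Hy^{n+1}$.

If $\Lambda(\Gamma)$ is a sphere and $\Gamma$ has no geometric action on $\Hy^{n+1}$, then $e(\Gamma)\geq n+c$, where $c>0$ depends only on the abstract group $\Gamma$.
\end{theorem}

Kinneberg proved the first paragraph for spherical limit sets and $\AC_u(-1)$ orbits. He asked whether topological dimension $n$ suffices, and whether the result holds for $n=1$. The first answer is therefore yes. The second is no, by Remark \ref{n=1}.

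\subsection{Method and organization}

After fixing notation in Section \ref{definitions}, we construct in Section \ref{energy} a non-constant function $u$ of finite $n$-energy on an open part of $\bdry\Gamma$. The devices used there (record scales, two envelopes, and an annular estimate) are those of the scalar construction in \cite{OAI26}, with the hypothesis on conformal dimension taking the place of planar duality.

The main task is to pass from one function to $n$ independent translates of it. The obstruction consists of continua on which all translates are constant; related equivalence relations appear in \cite{BoK15}. In Section \ref{null} we show that $u$ obeys a strictly better summability estimate along these continua. Comparing many expansions in pairs is also an idea of \cite{OAI26}, where it rests on separation by level sets in the plane. Our argument uses no separation, and obtains a power saving from the property of rapid decay. In Section \ref{positive}, dimension theory converts this saving into a map to $\R^n$ whose image has positive measure. Section \ref{proofs} blows this map up to a quasisymmetric chart, in the spirit of \cite{DS97,BK02}, and proves Theorems \ref{mainthm} and \ref{groups}. Section \ref{coarse} contains the proofs of Theorems \ref{snow} and \ref{entropy}. No result of \cite{OAI26} is assumed.

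\section{Definitions and Notation}\label{definitions}

We write $B(x,r)$ and $\overline B(x,r)$ for open and closed balls, $LB$ for the concentric dilate of a ball $B$, and $N_r(A)$ for the open $r$-neighborhood of $A$. We put $\osc(f,A)=\diam f(A)$ and write $|A|$ for the Lebesgue measure of $A\subset\R^k$. The symbols $\lesssim$ and $\approx$ hide constants that are independent of the points and scales being varied.

A homeomorphism is \emph{quasi-M\"obius} if it sends each four-tuple of cross-ratio
\[t=\frac{d(x_1,x_3)\,d(x_2,x_4)}{d(x_1,x_4)\,d(x_2,x_3)}\]
to one of cross-ratio at most $\eta(t)$, where $\eta$ is a homeomorphism of $[0,\infty)$. Between compact spaces, these are the same as the quasisymmetric homeomorphisms, for which we refer to \cite{Hei01}. An action is \emph{uniformly quasi-M\"obius} if one $\eta$ works for all elements, and \emph{strongly quasi-M\"obius} if this $\eta$ can be taken linear. It is \emph{cocompact on triples} if every triple of distinct points can be moved to a uniformly separated one.

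A compact space $Z$ is \emph{Ahlfors $Q$-regular} if balls of radius $r\leq\diam Z$ have Hausdorff $Q$-measure $\approx r^Q$. A set $A\subset Z$ is \emph{porous} if, for some $c>0$, each such ball contains a point at distance at least $cr$ from $A$.

A \emph{continuum} is a non-empty compact connected set. We often use boundary bumping: if a continuum $K$ is not contained in an open set $O$, then each point of $K\cap O$ is joined to $\partial O$ by a subcontinuum of $K\cap\overline O$.

\subsection{Boundaries of hyperbolic groups}

Let $\Gamma$ be a non-elementary hyperbolic group with word length $|g|$. Give $Z=\bdry\Gamma$ a visual metric $d$ of parameter $\e_0$, scaled to have diameter $1$. It is Ahlfors $Q$-regular for some $Q$ \cite{Coo93}; let $\mu$ be its Hausdorff measure. The action on $Z$ is minimal and strongly quasi-M\"obius, and each element is bi-Lipschitz.

Given $x\in Z$ and $0<r\leq1$, let $g^{-1}$ be a vertex at distance $\e_0^{-1}\log(1/r)+O(1)$ along a ray from the identity to $x$. Changing the base-point in the Gromov product gives the standard formula
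\[d(gy,gy')\approx\frac{r\,d(y,y')}{\max\{r,d(x,y)\}\max\{r,d(x,y')\}}.\]
Following the terminology of \cite{Kin15}, we call $g$ the \emph{elevator} of $B(x,r)$. For a uniform constant $H\geq2$, it has these properties:
\begin{enumerate}
\item[(E1)] $g$ is $(H/r)$-Lipschitz on $Z$, and $d(gy,gy')\geq d(y,y')/(Hr)$ on $B(x,r)$;
\item[(E2)] $g^{-1}B(gy,s)\subset B(y,Hrs)$ for $y\in B(x,r/2)$ and $s\leq1/H$;
\item[(E3)] $\diam g(Z\setminus B(x,Lr))\leq H/L$ for $L\geq1$.
\end{enumerate}

\begin{lemma}\label{nonporous}
If $A\subset Z$ is not porous, then there are $g_k\in\Gamma$ and balls $B_k$ with radii tending to $0$ such that $\diam g_k(Z\setminus B_k)\to0$ and $g_k(A\cap B_k)\to Z$ in the Hausdorff distance.
\end{lemma}

\begin{proof}
For $k\geq2$, choose a ball $B(x,r)$ contained in $N_{r/k^3}(A)$. Let $B_k=B(x,r/k)$ and let $g_k$ be the elevator of $B(x,r/k^2)$. Each point of $g_k(\frac12B_k)$ is within $H/k$ of $g_k(A\cap B_k)$. The rest of $Z$ has diameter at most $2H/k$, and $Z$ is perfect.
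\end{proof}

For fixed $R$, the \emph{shadow} $\Sh(g)$ is the set of endpoints of rays from the identity that pass within $R$ of $g$. Shadows with $|g|=k$ have diameter $\lesssim e^{-\e_0k}$, and a ball of radius $e^{-\e_0k}$ meets boundedly many of them. Given $\delta>0$, we can choose $R$ so that
\begin{equation}\label{shadow}
d(a,b)\geq\delta/3\quad\Longrightarrow\quad ga\in\Sh(g)\ \text{ or }\ gb\in\Sh(g).
\end{equation}
Indeed, a geodesic line from $ga$ to $gb$ passes near $g$, and triangles are thin.

Hyperbolic groups have the property of rapid decay \cite{dlH88}: there is $\sigma$ such that $\|f*f'\|_2\lesssim(1+L)^\sigma\|f\|_2\|f'\|_2$ whenever $f$ is supported in $\{|g|\leq L\}$. Apply this to the indicator functions of $\mathcal G^{-1}$ and $\mathcal G$, whose convolution has $\ell^1$-norm $(\#\mathcal G)^2$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{RD}
(\#\mathcal G)^2\lesssim(1+L)^{2\sigma}\,\#(\mathcal G^{-1}\mathcal G)\qquad\text{for }\mathcal G\subset\{|g|\leq L\}.
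\end{equation}

\subsection{Standing assumptions}\label{standing}

From now through Section \ref{chartsec}, we assume that
\begin{center}
$n\geq2$, $\ \Cdim Z=\dim Z=n$, \ and $Z$ is connected without local cut points.
\end{center}
Then $Z$ is annularly linearly connected \cite[proof of Corollary 1.2]{Mac10}. Increasing $H$, we obtain:
\begin{enumerate}
\item[(C1)] any $y,y'\in Z$ lie in a continuum of diameter at most $Hd(y,y')$;
\item[(C2)] any two points at distance $r$ from $x$ lie in a continuum contained in $\{r/H\leq d(x,\cdot)\leq Hr\}$.
\end{enumerate}
We fix $\lambda=16H^3$. Since $Z$ is doubling, two points on a continuum of diameter at most $Ls$ are joined by a chain on it with at most $C(L)$ steps, each smaller than $s/2$.

For each $p>n$ there is an Ahlfors $p$-regular metric $d_p$ on $Z$ that is quasisymmetrically equivalent to $d$. Its Hausdorff measure $\mu_p$ is doubling for $d$, and quasisymmetric maps on $Z$ are H\"older continuous. So there is $\alpha=\alpha(p)>0$ such that each $d_p$-Lipschitz function $h$ satisfies
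\begin{equation}\label{dp}
\osc(h,B(x,r))^p\lesssim\mu_p(B(x,r))\lesssim r^\alpha .
\end{equation}
Balls are always taken with respect to $d$.

\section{Functions of Finite Energy}\label{energy}

Let $f$ be a continuous real function on an open set $U\subset Z$. We call $f$ \emph{$\delta$-monotone} if the following holds whenever $r\leq\delta$ and $\overline B(x,r)\subset U$. Each $y\in B(x,r)$ is joined to $\{d(x,\cdot)=r\}$, within $\overline B(x,r)$, by a continuum on which $f\geq f(y)$, and also by one on which $f\leq f(y)$. This property passes to locally uniform limits, as one sees by taking Hausdorff limits of continua.

For a ball $B\subset U$ of radius $r$, let
\[\gap(f,B)=\sup_{E,E'}\Big(\min_{E'}f-\max_Ef\Big)^+,\]
where $E,E'$ range over the continua in $B$ of diameter at least $r/4$. If $f$ is $\delta$-monotone, $r\leq\delta$, and $2B\subset U$, then applying the definition to the balls $B(y,r/2)$, $y\in B$, gives
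\begin{equation}\label{oscgap}
\osc(f,B)\leq\gap(f,2B).
\end{equation}

\begin{definition}
Let $V\subset Z$ be open. A continuous map $F\colon V\to\R^m$ has \emph{finite energy} if there are $\delta>0$ and a finite Borel measure $\nu$ on $V$ such that the coordinates of $F$ are $\delta$-monotone and
\begin{equation}\label{loewner}
\gap(\psi\circ F,B)^n\leq\int_{2\lambda B}|\nabla\psi|^n\circ F\,d\nu
\end{equation}
for all $\psi\in C^1(\R^m)$ and all balls $B$ of radius at most $2\delta$ with $2\lambda B\subset V$.
\end{definition}

Taking $\psi$ to be a coordinate function, we get for all small balls with $4\lambda B\subset V$
\begin{equation}\label{RR}
\osc(F,B)^n\lesssim\nu(4\lambda B).
\end{equation}
The goal of this section is the following.

\begin{prop}\label{scalar}
There are a connected open set $U\subset Z$ and a non-constant function $u\colon U\to[0,1]$ such that, for any $\gamma_1,\dots,\gamma_m\in\Gamma$, the map $(u\circ\gamma_1,\dots,u\circ\gamma_m)$ has finite energy on $\bigcap_i\gamma_i^{-1}U$.
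\end{prop}

\subsection{Monotone functions}

\begin{lemma}\label{ring}
Let $f$ be $\delta$-monotone on $U$, let $r\leq\delta$, and let $B(x,2Hr)\subset U$.
\begin{enumerate}
\item[(i)] For $0<\theta\leq1$, there is a point $y$ with $r/H\leq d(x,y)\leq Hr$ and
\[\osc(f,B(x,r))\leq C(\theta)\osc(f,B(y,\theta r)).\]
\item[(ii)] Let $\rho\leq r/(4H^2)$. Suppose that $\osc(f,B)^n\leq\nu(4\lambda B)$ for all balls $B$ of radius at least $\rho/(8\lambda H)$ with $4\lambda B\subset B(x,r)$. Then
\[\osc(f,B(x,\rho))^n\lesssim\nu(B(x,r))/\log(r/\rho).\]
\end{enumerate}
\end{lemma}

\begin{proof}
By monotonicity, there are two points at distance $r$ from $x$ where the values of $f$ differ by at least $\frac12\osc(f,B(x,r))$. Join them using (C2), and take a chain of boundedly many steps smaller than $\theta r$. This gives (i).

For (ii), apply (i) with $\theta=1/(8\lambda H)$ at each radius $r_i=(4H^2)^{-i}r\geq\rho$, $i\geq1$. We get balls $B_i$ with $\nu(4\lambda B_i)\gtrsim\osc(f,B(x,\rho))^n$. The balls $4\lambda B_i$ lie in the disjoint annuli $\{r_i/(2H)<d(x,\cdot)<2Hr_i\}$. Now sum over $i$.
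\end{proof}

\begin{lemma}\label{straight}
Let $f\in C(Z)$ satisfy $f\leq0$ on a continuum $E$ and $f\geq1$ on a continuum $E'$. There is a continuous $\tilde f\colon Z\to[0,1]$, equal to $0$ on $E$ and to $1$ on $E'$, such that the sets $\{\tilde f\leq t\}$ and $\{\tilde f\geq t\}$ are connected for $t\in[0,1]$, and $\osc(\tilde f,B)\leq\osc(f,3HB)$ for every ball $B$. In particular, $\tilde f$ is $\delta$-monotone if $2\delta<\min\{\diam E,\diam E'\}$.
\end{lemma}

\begin{proof}
Truncate $f$ to take values in $[0,1]$. With $C$ ranging over continua, put
\[f_1(x)=\max_{C\supset E'\cup\{x\}}\min_Cf,\qquad\tilde f(x)=\min_{C\supset E\cup\{x\}}\max_Cf_1.\]
Then $f_1\leq f$ and $\tilde f\geq f_1$, and both have the required values on $E$ and $E'$. If $x,y$ lie in a continuum $K$, then $f_1(y)\geq\min\{f_1(x),\min_Kf\}$. So either $f_1$ is constant on $K$ or $f_1(K)\subset f(K)$. Likewise, either $\tilde f$ is constant on $K$ or $\tilde f(K)\subset f_1(K)$. With (C1), this gives continuity and the oscillation bound. It also shows that $\tilde f$ is locally constant on $O=\{\tilde f>f_1\}$.

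The sets $\{f_1\geq t\}$ and $\{\tilde f\leq t\}$ are connected by definition. The set $\{\tilde f\geq t\}$ is the union of $\{f_1\geq t\}$ and the closures of some components of $O$. Each such component has a boundary point, at which $f_1=\tilde f\geq t$. So $\{\tilde f\geq t\}$ is connected too. The last assertion follows by boundary bumping.
\end{proof}

\subsection{Energy at a fixed scale}

For $f\in C(Z)$ and $s>0$, define a measure
\[m_s^f(D)=s^{-Q}\int_D\osc(f,B(x,s))^n\,d\mu(x).\]
If $d(y,y')<s/2$, then $|f(y)-f(y')|^n\lesssim m_s^f(B(y,s/2))$. Summing along a chain supplied by (C1), and then integrating, we find for $L\geq1$
\begin{equation}\label{chain}
\begin{aligned}
\osc(f,B(x,Ls))^n&\leq C(L)\,m_s^f(B(x,4HLs)),\\
m_{Ls}^f(D)&\leq C(L)\,m_s^f(N_{4HLs}(D)).
\end{aligned}
\end{equation}

For $R\geq4$, let $\ell(R)$ be the infimum of $m^f_{r/R}(\lambda B)$ over the following data: a ball $B$ of radius $r\leq1/\lambda$, continua $E,E'\subset B$ of diameter at least $r/4$, and $f\in C(Z)$ with $f\leq0$ on $E$ and $f\geq1$ on $E'$. For such balls and all $f\in C(Z)$,
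\begin{equation}\label{ell}
\ell(R)\gap(f,B)^n\leq m_{r/R}^f(\lambda B).
\end{equation}

\begin{lemma}\label{bounded}
The function $\ell$ is bounded above, and it is bounded away from zero on bounded intervals.
\end{lemma}

\begin{proof}
The lower bound follows from \eqref{chain}. For the upper bound, let $p>n$. Apply Lemma \ref{straight} to a $d_p$-Lipschitz function and two disjoint non-degenerate continua, and call the result $h$. By \eqref{dp} and H\"older's inequality,
\begin{equation}\label{slow}
0<m_r^h(Z)\lesssim r^{-Q}\Big(\int\mu_p(B(x,r))\,d\mu(x)\Big)^{n/p}\lesssim r^{-Q(1-n/p)}.
\end{equation}
For small $r$, \eqref{oscgap} and \eqref{ell} give $\ell(R)\osc(h,B(x,r))^n\leq m^h_{2r/R}(B(x,2\lambda r))$. Integrating in $x$ yields
\[\ell(R)\,m_r^h(Z)\leq C_1\,m^h_{2r/R}(Z),\]
where $C_1$ is independent of $R$ and $p$. If $\ell(R)\geq2C_1$, then $m_r^h(Z)$ at least doubles each time $r$ is divided by $R/2$. This contradicts \eqref{slow} when $p$ is so close to $n$ that $(R/2)^{Q(1-n/p)}<2$.
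\end{proof}

\subsection{Proof of Proposition \ref{scalar}}

There is a sequence $R_k\to\infty$ with $\ell(R_k)\lesssim\ell(R)$ for all $4\leq R\leq R_k$. Indeed, if $\inf\ell>0$, any sequence works by Lemma \ref{bounded}. Otherwise choose $R_k\in[4,k]$ with $\ell(R_k)\leq2\inf_{[4,k]}\ell$; the same lemma forces $R_k\to\infty$. Put $s_k=1/R_k$ and $\ell_k=\ell(R_k)$. By \eqref{ell},
\begin{equation}\label{record}
\gap(f,B)^n\lesssim\ell_k^{-1}m_{s_k}^f(\lambda B)
\end{equation}
for all $f\in C(Z)$ and all balls with radius in $[4s_k,1/\lambda]$.

Choose data $B_k=B(x_k,r_k)$, $E_k$, $E_k'$, $f_k$ with $m^{f_k}_{r_ks_k}(\lambda B_k)\leq2\ell_k$. Let $g_k$ be the elevator of $\lambda B_k$, and set $u_k=\tilde f_k\circ g_k^{-1}$. We may assume that $g_kx_k\to z$. The sublevel and superlevel sets of $u_k$ are connected and have diameter at least $1/(4H\lambda)$. So $u_k$ is $\delta$-monotone with $\delta=1/(10H\lambda)$. By (E1), (E2), Lemma \ref{straight}, and \eqref{chain}, for large $k$,
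\begin{equation}\label{mass}
m_{s_k}^{u_k}\big(B(z,\tfrac1{3H})\big)\lesssim m^{f_k}_{3H^2\lambda r_ks_k}(\tfrac\lambda2B_k)\lesssim m_{r_ks_k}^{f_k}(\lambda B_k)\leq2\ell_k .
\end{equation}

Combine \eqref{oscgap}, \eqref{record}, \eqref{mass}, and Lemma \ref{ring}(ii). For each small $\rho$ and all $k\geq k(\rho)$, we obtain $\osc(u_k,B(x,\rho))^n\lesssim1/\log(\delta/\rho)$, uniformly for $x\in\overline B(z,\frac1{4H})$. Hence a subsequence of $u_k$ converges uniformly on this closed ball to a function $u$. Let $U$ be the component of $B(z,\frac1{4H})$ that contains $z$. The function $u$ takes the values $0$ and $1$ in $\overline B(z,H/\lambda)$, which lies in $U$ by (C1).

Now let $F=(u\circ\gamma_i)_i$, $F_k=(u_k\circ\gamma_i)_i$, and $V=\bigcap_i\gamma_i^{-1}U$. The $\gamma_i$ are bi-Lipschitz. So the coordinates of the $F_k$, and hence those of $F$, are $\delta'$-monotone for some $\delta'\leq1/(2\lambda)$. Also, by \eqref{chain} and \eqref{mass}, the restrictions to $V$ of
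\[\nu_k=\ell_k^{-1}\sum_im_{s_k}^{u_k\circ\gamma_i}\]
have bounded mass. Let $\nu$ be a weak limit of a subsequence. If $B$ has radius at most $2\delta'$, $2\lambda B\subset V$, and $\psi\in C^1$, then, uniformly for $x\in\lambda B$,
\[\osc(\psi\circ F_k,B(x,s_k))\leq\big(|\nabla\psi|(F(x))+o(1)\big)\osc(F_k,B(x,s_k)).\]
Apply \eqref{record} to $\psi\circ F_k$ and let $k\to\infty$. This gives \eqref{loewner} for a constant multiple of $\nu$. \qed

\section{Null Continua}\label{null}

Fix $u$ and $U$ as in Proposition \ref{scalar}.

\begin{definition}
A continuum $K\subset Z$ is \emph{null} if, for each $\gamma\in\Gamma$, the function $u$ is constant on every subcontinuum of $\gamma K\cap U$. For $\delta>0$, let $A_\delta$ be the closure of the union of the null continua of diameter at least $\delta$.
\end{definition}

Translates of null continua are null. We write $r^{-o(1)}$ for a quantity that is $O(r^{-\eta})$ as $r\to0$ for every $\eta>0$. For $p>0$, say that $u$ is \emph{$p$-tame} if, for each compact $D\subset U$,
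\[\sum_{x\in P}\osc(u,B(x,r))^p\leq r^{-o(1)}\]
uniformly over $r$-separated sets $P\subset D$. By \eqref{RR}, $u$ is $n$-tame. The key estimate of the paper improves the exponent on $A_\delta$ by the fixed factor
\[\chi=\frac{6Q+1}{6Q+2}<1.\]

\begin{prop}\label{saving}
Suppose that $u$ is $p$-tame. Let $A\subset A_\delta\cap U$ be compact, and let $q>\chi p$. Then, uniformly over $r$-separated sets $P\subset A$,
\[\sum_{x\in P}|u(A\cap B(x,r))|^q\leq r^{-o(1)}.\]
\end{prop}

Here is the idea. If $u$ takes many values on $A\cap B$, then three long null continua pass through $B$ at well-separated values. Two balls in which these triples look alike determine an element $g\in\Gamma$, and $u$ must oscillate on the shadow of $g$ or of $g^{-1}$. There are roughly as many such $g$ as there are \emph{pairs} of balls, and this is too many.

\begin{proof}
Decrease $\delta$ so that $D=\overline{N_{2\delta}(A)}\subset U$, and choose shadows satisfying \eqref{shadow}. Let $r$ be small and $0<t\leq1$. Let $\mathcal B$ be the family of balls $B=B(x,r)$, $x\in P$, with $|u(A\cap B)|>t$, and put $M=\#\mathcal B$. Summing over dyadic values of $t$, it suffices to prove, uniformly in $t$, that
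\begin{equation}\label{weak}
M\leq r^{-o(1)}t^{-\chi p}.
\end{equation}

We use tameness in the following form. Suppose that $r^C\leq s\leq1$, that $S_j\subset D$ are sets of diameter $\lesssim s$, and that each ball of radius $s$ meets boundedly many of them. Then
\begin{equation}\label{T}
\sum_j\osc(u,S_j)^p\leq T,\qquad\text{where }1\leq T=T(r)\leq r^{-o(1)}.
\end{equation}
This follows by splitting the family into boundedly many separated subfamilies. All constants in our three uses of \eqref{T} are independent of $r$ and $t$, so one $T$ serves for them all. The first use gives $Mt^p\leq T$. Set
\[\rho=c\,Mt^p/T\leq c,\]
where $c\in(0,1)$ is a small constant. If $\rho<r$, then $M\lesssim r^{-Q}$ gives $Mt^p\lesssim TM^{-1/Q}$. This implies \eqref{weak}, because $Q/(Q+1)\leq\chi$. So assume that $\rho\geq r$.

\emph{Step 1: three marked points.} Let $B\in\mathcal B$. The set $u(A\cap B)$ has measure greater than $t$, so it contains three numbers whose mutual distances exceed $t/4$. By the definition of $A_\delta$, there are null continua $K_1(B),K_2(B),K_3(B)$ of diameter at least $\delta$ that meet $B$ at points where the values of $u$ differ pairwise by more than $t/4$. Through each of these points, take a subcontinuum $K_i'(B)\subset K_i(B)\cap2B$ of diameter at least $r$. The function $u$ is constant on $K_i'(B)$.

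Call $B$ \emph{good} if for each $i$ there is $a_i(B)\in K_i'(B)$ with
\begin{equation}\label{good}
\osc(u,B(a_i(B),\rho r))\leq t/16.
\end{equation}
If $B$ is not good, then $2B$ contains at least $1/\rho$ points that are $\rho r$-separated and at which this bound fails. By \eqref{T} with $s=\rho r\geq r^2$, the number of such balls is $\lesssim\rho Tt^{-p}=cM$. For small $c$, at least $M/2$ balls are therefore good.

\emph{Step 2: matching the triples.} Let $g_B$ be the elevator of $4B$. Partition $Z$ into $\lesssim\rho^{-Q}$ sets of diameter less than $\rho/(4H)$. There is a family $\mathcal B'$ of $\gtrsim\rho^{3Q}M$ good balls such that, for each $i$, the points $g_Ba_i(B)$, $B\in\mathcal B'$, all lie in one set of the partition. Put $\mathcal G=\{g_B:B\in\mathcal B'\}$.

Each $g_B(B)$ contains a ball of radius $1/(4H)$, and the balls $B$ have bounded overlap. Hence $B\mapsto g_B$ has bounded multiplicity, and $\#\mathcal G\gtrsim\rho^{3Q}M$. Since $|g_B|\lesssim\log(1/r)$, inequality \eqref{RD} gives
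\begin{equation}\label{many}
(\rho^{3Q}M)^2\leq r^{-o(1)}\,\#(\mathcal G^{-1}\mathcal G).
\end{equation}

\emph{Step 3: each match forces oscillation on a shadow.} Let $g=g_B^{-1}g_{B'}$ with $B,B'\in\mathcal B'$, and write $a_i=a_i(B')$. By (E2), $ga_i\in B(a_i(B),\rho r)$. By \eqref{good}, the three values $u(ga_i)$ differ pairwise by more than $t/8$. So do the three values $u(a_i)$. We claim that
\begin{equation}\label{alternative}
\osc(u,\Sh(g)\cap D)>t/8\quad\text{or}\quad\osc(u,\Sh(g^{-1})\cap D)>t/8.
\end{equation}

Fix $i$, and let $O=B(a_i,\delta/3)\cap g^{-1}B(ga_i,\delta/3)$. The continuum $K_i(B')$ is not contained in $O$, so it has a subcontinuum $K\subset\overline O$ joining $a_i$ to a point $b\in\partial O$. Both $K$ and $gK$ lie in $D$. As $K_i(B')$ is null,
\[u(a_i)=u(b)\quad\text{and}\quad u(ga_i)=u(gb).\]
Either $d(a_i,b)\geq\delta/3$ or $d(ga_i,gb)\geq\delta/3$. By \eqref{shadow}, the first case gives $u(ga_i)\in u(\Sh(g)\cap D)$, and the second gives $u(a_i)\in u(\Sh(g^{-1})\cap D)$. Two of the three indices fall in the same case, which proves \eqref{alternative}.

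\emph{Step 4: counting.} Elements of $\mathcal G^{-1}\mathcal G$ have length $\lesssim\log(1/r)$. Apply \eqref{T} to the sets $\Sh(g)\cap D$, one word length at a time. With \eqref{alternative}, this gives
\[\#(\mathcal G^{-1}\mathcal G)\lesssim\log(1/r)\,T\,t^{-p}.\]
Insert this bound and the value of $\rho$ into \eqref{many}. We obtain $M^{6Q+2}t^{6Qp}\leq r^{-o(1)}t^{-p}$, which is \eqref{weak}.
\end{proof}

The next consequence is needed only for condition (iv) of Theorem \ref{groups}.

\begin{lemma}\label{porous}
Each set $A_\delta$ is porous.
\end{lemma}

\begin{proof}
Suppose not, and apply Lemma \ref{nonporous} to the union $N$ of the null continua of diameter at least $\delta$. We may assume that $g_k(Z\setminus B_k)$ converges to a point $z$. For large $k$, each point of $g_k(N\cap B_k)$ lies in a null continuum that meets $g_k(Z\setminus B_k)$. Thus each $x\neq z$ belongs to $A_{d(x,z)/2}$. Translating by an element that moves $z$, we conclude that $A_{\delta'}=Z$ for some $\delta'>0$.

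By (C1), $\osc(u,B)\leq|u(3HB)|$. Proposition \ref{saving} now says that if $u$ is $p$-tame, then it is $q$-tame for all $q>\chi p$. By iteration, $u$ is $q$-tame for every $q>0$.

This is impossible. Put $\theta=1/(8H^3)$ and apply Lemma \ref{ring}(i) to both $B(x,r)$ and $B(x,4H^2r)$. We get points $y,y'\in\overline B(x,4H^3r)$ with $d(y,y')\geq3Hr$, such that the oscillation of $u$ on each of $B(y,\theta r)$ and $B(y',\theta r)$ is at least $c_0\osc(u,B(x,r))$. Here $c_0>0$ is uniform. Start with a sufficiently small ball $B(x,r_0)$ on which $u$ is not constant, and repeat this construction. By the choice of $\theta$, the descendants of $y$ remain within $r$ of $y$, and similarly for $y'$. After $j$ steps we have $2^j$ balls of radius $\theta^jr_0$, with $\theta^jr_0$-separated centers in a fixed compact subset of $U$, and $u$ has oscillation $\gtrsim c_0^j$ on each. So $u$ is not $q$-tame if $2c_0^q>1$.
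\end{proof}

\section{An Image of Positive Measure}\label{positive}

Let $\mathcal U=\{u\circ\gamma:\gamma\in\Gamma\}$, where $u\circ\gamma$ has domain $\gamma^{-1}U$. Tuples of functions are defined on the intersection of their domains.

\begin{prop}\label{image}
Suppose that $Z$ satisfies \textup{(iii)} or \textup{(iv)} of Theorem \ref{groups}. Then there are $v_1,\dots,v_n\in\mathcal U$ such that the image of $(v_1,\dots,v_n)$ has positive measure in $\R^n$.
\end{prop}

We use three classical facts about separable metric spaces \cite[Chapters III and VI]{HW41}. A countable union of closed sets of dimension at most $k$ has dimension at most $k$. If $\dim S\leq k$, with $k\geq0$, then any two disjoint closed sets are separated by a closed set $L$ with $\dim(L\cap S)\leq k-1$. Finally, a compact space of dimension at least $k$ has a continuous map to $\R^k$ with a stable value; the image of every sufficiently close map then contains a ball.

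\begin{lemma}\label{dichotomy}
Let $K\subset Z$ be $\sigma$-compact with $\dim K\geq k\geq1$. Then one of the following holds:
\begin{enumerate}
\item[(1)] for some $v\in\mathcal U$, the set $\{t:\dim(K\cap v^{-1}(t))\geq k-1\}$ has positive outer measure;
\item[(2)] $\dim(K\cap A_{1/j})\geq k$ for some integer $j\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $K$ is compact. Suppose that both statements fail. For each $v\in\mathcal U$, choose a countable dense set of $t\in\R$ with $\dim(K\cap v^{-1}(t))\leq k-2$. Let $S$ be the union of all these level sets. Every continuum in $K\setminus S$ is null, since an interval that misses a dense set is a point.

The $\sigma$-compact set $N=K\cap\bigcup_jA_{1/j}$ has dimension at most $k-1$. So it has a countable base whose members have relative boundaries of dimension at most $k-2$. Let $S'$ be the union of these boundaries. Then $\dim(N\setminus S')\leq0$. Also $\dim(S\cup S')\leq k-2$, because all the sets in this union are $\sigma$-compact.

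The set $K\setminus(S\cup S')$ contains a non-degenerate continuum. To see this when $k\geq2$, choose two disjoint closed subsets of $K$ all of whose separators have dimension at least $k-1$, and take a separator that meets $S\cup S'$ in dimension at most $k-3$. After $k-1$ such steps we have a compact set of positive dimension that misses $S\cup S'$, and it has a non-degenerate component. This continuum is null, so it lies in $N\setminus S'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{image}]
Choose $q$ with $\max\{1,\chi n\}<q<n$, and define $p_1$ by
\[\frac1q+\frac{n-1}{p_1}=1.\]
Then $p_1>n$. Fix $p\in(n,p_1)$, and let $\mathcal L$ be a countable set of $d_p$-Lipschitz functions that is dense in $C(Z)$.

Call a $\sigma$-compact set $K$ \emph{$k$-large} if there is $\Phi\in\mathcal U^k$ with $|\Phi(K)|>0$, or if there are $\Phi\in(\mathcal U\cup\mathcal L)^k$ and $j$ with $|\Phi(K\cap A_{1/j})|>0$. For $k=0$, this means that $K$ is non-empty. There are countably many choices of $\Phi$ and $j$, and all the images are $\sigma$-compact. Fubini's theorem therefore gives the following: if $v\in\mathcal U$ and $K\cap v^{-1}(t)$ is $(k-1)$-large for a set of $t$ of positive outer measure, then $K$ is $k$-large, by means of a map whose first coordinate is $v$.

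It follows by induction that $\dim K\geq k$ implies that $K$ is $k$-large. In case (1) of Lemma \ref{dichotomy}, use the previous sentence. In case (2), take a map with a stable value on a compact subset of $K\cap A_{1/j}$, and approximate it by a map in $\mathcal L^k$.

We next note that $\dim u^{-1}(t)\geq n-1$ for a set of $t$ of positive outer measure. Under (iii), this holds because $u^{-1}(t)$ separates $U$ for each $t$ interior to $u(U)$. Under (iv), apply Lemma \ref{dichotomy} to $K=Z$ and $k=n$. Case (2) is excluded by Lemma \ref{porous}, and the level sets of $u\circ\gamma$ are homeomorphic to those of $u$.

Thus $Z$ is $n$-large by means of a map $\Phi=(u,f_2,\dots,f_n)$. We are done if all $f_i\in\mathcal U$. Suppose instead that some $f_i\in\mathcal L$. Then $|\Phi(A)|>0$ for a compact set $A\subset A_{1/j}$ in the domain of $\Phi$. Cover $A$ by the balls $B$ of radius $r$ centered on a maximal $r$-separated subset of $A$. By H\"older's inequality,
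\[|\Phi(A)|\leq\sum_B|u(A\cap B)|\prod_{i=2}^n\osc(f_i,B)
\leq\Big(\sum_B|u(A\cap B)|^q\Big)^{\frac1q}\prod_{i=2}^n\Big(\sum_B\osc(f_i,B)^{p_1}\Big)^{\frac1{p_1}}.\]
The first factor is $r^{-o(1)}$ by Proposition \ref{saving}. The factors with $f_i\in\mathcal U$ are bounded by \eqref{RR}. For $f_i\in\mathcal L$, \eqref{dp} gives
\[\sum_B\osc(f_i,B)^{p_1}\lesssim r^{\alpha(p_1-p)/p}\sum_B\mu_p(B)\lesssim r^{\alpha(p_1-p)/p}.\]
Letting $r\to0$, we get $|\Phi(A)|=0$, a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{mainthm} and \ref{groups}}\label{proofs}

\subsection{A quasisymmetric chart}\label{chartsec}

We need two results of Bonk and Kleiner \cite[Theorem 3.4 and Lemma 2.1]{BK02}.
\begin{enumerate}
\item[(BK1)] Let $X$ be a compact metric space whose non-empty open subsets have dimension at least $n$. A continuous map $X\to\R^n$ of bounded multiplicity restricts, on a dense open subset of $X$, to a covering of an open subset of $\R^n$.
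\item[(BK2)] Let $X,Y$ be compact, and let $\phi_k\colon D_k\to Y$ be uniformly quasi-M\"obius embeddings of subsets $D_k\subset X$. Suppose that $D_k\to X$ and $\phi_k(D_k)\to Y$ in the Hausdorff distance, and that each $\phi_k$ sends some uniformly separated triple to a uniformly separated triple. Then a subsequence converges to a quasi-M\"obius homeomorphism $X\to Y$.
\end{enumerate}

\begin{prop}\label{chart}
Suppose that $F\colon V\to\R^n$ has finite energy and $|F(V)|>0$. Then $Z$ is quasisymmetrically equivalent to $\Sp^n$.
\end{prop}

\begin{proof}
Let $\nu$ be as in \eqref{loewner}. Put $s_0=1/(20\lambda H)$ and $\Lambda=20H/s_0$.

\emph{Step 1: choosing where to blow up.} Take a compact $D\subset V$ with $|F(D)|>0$. By the Lebesgue decomposition of $F_*(\nu|_D)$, there is a compact $Y\subset F(D)$, with $|Y|>0$, on which this measure has bounded density. Put $G=D\cap F^{-1}(Y)$. Then $F(G)=Y$, and
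\begin{equation}\label{density}
\nu(G\cap F^{-1}(S))\lesssim|S|\qquad\text{for all Borel sets }S\subset\R^n.
\end{equation}
Cover $G$ by the balls $B$ of radius $r$ centered on a maximal $r$-separated subset. As $r\to0$,
\[\sum_B\osc(F,B)^n\gtrsim|Y|,\qquad\sum_B\nu(\Lambda B)\lesssim1,\qquad\sum_B\nu(\Lambda B\setminus G)\lesssim\nu(N_{\Lambda r}(G)\setminus G)\to0.\]
Comparing these sums, we find balls $B_k=B(x_k,r_k)$ with $r_k\to0$, and positive numbers $\eta_k\to0$, such that $w_k=\osc(F,B_k)$ is positive and
\begin{equation}\label{choice}
\nu(\Lambda B_k)\lesssim w_k^n,\qquad\nu(\Lambda B_k\setminus G)\leq(\eta_kw_k)^n.
\end{equation}

\emph{Step 2: continua are not collapsed.} Let $k$ be large, let $B=B(x,r)$ satisfy $2\lambda B\subset\Lambda B_k$, and let $E\subset B$ be a continuum of diameter at least $r/4$. We claim that
\begin{equation}\label{reverse}
\osc(F,\tfrac12B)\lesssim a:=\osc(F,E)+\eta_kw_k .
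\end{equation}
Fix $\xi\in F(E)$ and $x'\in\frac12B$, and let $b=\|F(x')-\xi\|_\infty$. The coordinates of $F$ are monotone, so there is a continuum $E'\subset B$ of diameter at least $r/4$ on which $|F-\xi|\geq b$. Suppose that $b>a$. Choose $\psi\in C^1(\R^n)$ equal to $0$ on $\overline B(\xi,a)$ and to $1$ outside $B(\xi,b)$, with
\[|\nabla\psi(\zeta)|\leq\frac2{|\zeta-\xi|\log(b/a)}.\]
Then $\gap(\psi\circ F,B)\geq1$. Estimate the integral in \eqref{loewner} by \eqref{density} on $G$ and by \eqref{choice} off $G$. This gives
\[1\lesssim(\log(b/a))^{1-n}+(\log(b/a))^{-n}.\]
As $n\geq2$, we get $b\lesssim a$, which proves \eqref{reverse}.

Taking $E\subset\overline B(x,r/4)$ in \eqref{reverse} shows that $\osc(F,\frac12B)\lesssim\osc(F,\frac38B)+\eta_kw_k$. Iterate this, and then apply \eqref{reverse} once more. For $L\geq1$, we obtain
\begin{equation}\label{reverse2}
\osc(F,B(x,Ls))\leq C(L)\big(\osc(F,E)+\eta_kw_k\big)
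\end{equation}
whenever $B(x,4\lambda Ls)\subset\Lambda B_k$ and $E\subset V$ is a continuum through $x$ with $\diam E\geq s$.

\emph{Step 3: the limit map.} Let $g_k$ be the elevator of $\Lambda B_k$, and assume that $g_kx_k\to z$. Let $\Omega=B(z,s_0)$, and let $X$ be the closure of $B(z,s_0/10)$. For large $k$, (E1) and (E2) give $g_kB_k\subset X$ and $g_k^{-1}\Omega\subset\frac\Lambda{10\lambda}B_k$. Define
\[F_k=w_k^{-1}\big(F\circ g_k^{-1}-F(x_k)\big),\qquad\nu_k=w_k^{-n}(g_k)_*(\nu|_{\Lambda B_k}).\]
By \eqref{RR}, \eqref{choice}, and Lemma \ref{ring}(ii), the maps $F_k$ are uniformly bounded and equicontinuous on $\Omega$. The measures $\nu_k$ have bounded mass. Pass to limits $F_\infty$ and $\nu_\infty$. Then $\osc(F_\infty,X)\geq1$.

For $x\in X$, write $\omega(x,s)=\osc(F_\infty,B(x,s))$. For $s\leq s_0/4$ we have:
\begin{enumerate}
\item[(a)] $\omega(x,s)^n\lesssim\nu_\infty(B(x,5\lambda H^2s))$;
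\item[(b)] $\nu_\infty(\Omega\cap F_\infty^{-1}(S))\lesssim|S|$ for open sets $S\subset\R^n$;
\item[(c)] $\omega(x,2s)\lesssim\osc(F_\infty,E)$ for continua $E\subset\Omega$ with $x\in E$ and $\diam E\geq s$.
\end{enumerate}
Here (a) comes from \eqref{RR}, (b) from \eqref{density} and \eqref{choice}, and (c) from \eqref{reverse2} with $L=2H^2$.

\emph{Step 4: bounded multiplicity.} By (c), $\omega(x,3s/2)\lesssim\omega(x,s)$ for $s\leq s_0/4$. Also $\omega(x,s_0/4)\geq1$. So $\omega(x,\cdot)$ is positive and doubling, and it tends to $0$ with $s$.

Suppose that $y_1,\dots,y_N\in X$ are distinct points with the same image $\xi$. For small $t$, choose $t_i$ with $\omega(y_i,t_i)\approx t$. These radii tend to $0$ with $t$, so we may assume that the balls $B(y_i,t_i)$ are disjoint. By (a) and doubling, each has $\nu_\infty$-measure $\gtrsim t^n$. All of them map into $B(\xi,Ct)$, so (b) gives $N\lesssim1$.

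Finitely many translates of any non-empty open set cover $Z$, so each such set has dimension $n$. By (BK1), $F_\infty$ restricts to a homeomorphism $\phi$ from an open set $O\subset B(z,s_0/10)$ onto a Euclidean ball. For $x,y\in O$, apply (c) to the preimage under $\phi$ of the segment from $\phi(x)$ to $\phi(y)$. We find that
\[|\phi(x)-\phi(y')|\lesssim|\phi(x)-\phi(y)|\qquad\text{whenever }y'\in O\text{ and }d(x,y')\leq d(x,y).\]
A map with this property from a connected doubling space to a doubling space is quasisymmetric \cite[Theorem 10.19]{Hei01}.

\emph{Step 5: from the chart to the sphere.} Fix $x\in O$, and let $h_k$ be the elevator of $B(x,1/k)$. Consider a triple formed by $x$ and points at distances $1/(2k)$ and $1/(4k)$ from $x$. Its image under $h_k$ is uniformly separated. Its image under $\phi$ has mutual distances $\approx\tau_k$, where $\tau_k\to0$. Define $\phi_k\colon h_kO\to\Sp^n$ by composing $\tau_k^{-1}(\phi\circ h_k^{-1}-\phi(x))$ with inverse stereographic projection. These maps are uniformly quasi-M\"obius. Their domains converge to $Z$ by (E3), and their images converge to $\Sp^n$. Now apply (BK2).
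\end{proof}

\subsection{Proof of Theorem \ref{groups}}

Clearly (i) implies (ii). That (ii) implies (iii) and (iv) is classical \cite[Chapter IV]{HW41}; for (iv), note that an $n$-dimensional subset of $\Sp^n$ has interior points.

Assume (iii) or (iv), and let $Z=\bdry\Gamma$. We first check that $Z$ is connected and has no local cut points. This is part of (iii). Suppose that it fails under (iv). As $Z$ is not a circle, $\Gamma$ splits non-trivially over a finite or two-ended subgroup $C$, by the theorems of Stallings and Bowditch \cite[Theorem 6.2]{Bow98a}. The vertex groups have infinite index and are quasi-convex \cite[Section 1]{Bow98a}.

For an infinite hyperbolic group $G$, the number $\dim\bdry G$ is the largest $k$ with $H^{k+1}(G;\Z G)\neq0$ \cite{BM91}. Moreover, the cohomology of $G$ commutes with direct sums. Since $n\geq2$, we have $H^n(C;\Z\Gamma)=0$. The Mayer--Vietoris sequence then shows that some vertex group has a limit set $A$ of dimension $n$. By (iv), $A$ is not porous, so translates of $A$ converge to $Z$ by Lemma \ref{nonporous}. By quasi-convexity, only finitely many translates of $A$ have diameter at least $1/2$. Hence $A=Z$, which contradicts infinite index.

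The assumptions of Section \ref{standing} therefore hold. By Propositions \ref{scalar}, \ref{image}, and \ref{chart}, $Z$ is quasisymmetrically equivalent to $\Sp^n$. By Tukia's theorem \cite{Tuk86}, which is the case $Z=\Sp^n$ of Theorem \ref{BK}, the action is quasisymmetrically conjugate to a M\"obius action. This action is properly discontinuous and cocompact on triples, so its extension to $\Hy^{n+1}$ is geometric. \qed

\subsection{Proof of Theorem \ref{mainthm}}

We begin with a standard observation.

\begin{lemma}\label{identify}
Suppose that a uniformly quasi-M\"obius action $\Gamma_0\acts Z$ on a perfect compact metric space is properly discontinuous and cocompact on triples. Then $\Gamma_0$ is hyperbolic, and $Z$ is equivariantly quasisymmetric to $\bdry\Gamma_0$.
\end{lemma}

\begin{proof}
By Bowditch \cite{Bow98b}, $\Gamma_0$ is hyperbolic and $Z$ is equivariantly homeomorphic to $\bdry\Gamma_0$. Identify these spaces. A four-tuple can be moved so that $x_1,x_2,x_4$ are uniformly separated in both metrics. Its cross-ratio in either metric is then comparable to $d(x_1,x_3)/d(x_2,x_3)$. So a sequence of cross-ratios tends to $0$, or to $\infty$, in one metric exactly when it does in the other. Thus the identity is quasi-M\"obius.
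\end{proof}

Let $Z$ and $\Gamma$ be as in Theorem \ref{mainthm}. Only the sufficiency of $\Cdim Z=n$ needs proof. Let $G$ be the closure of the image of $\Gamma$ in the homeomorphism group of $Z$. It is uniformly quasi-M\"obius. By the Arzel\`a--Ascoli theorem, it is locally compact and acts properly and cocompactly on triples. Hence $G$ is a hyperbolic locally compact group with boundary $Z$ \cite[Theorem A]{CD14}. It fixes no point of $Z$, so it is non-amenable. It acts faithfully, so it has no non-trivial compact normal subgroup. By \cite[Section 5]{CCMT15}, $G$ is then either a virtually connected simple Lie group of rank one, or totally disconnected.

In the second case $G$ is discrete, by the following known argument (compare \cite{RS97,Mj12}). A locally compact group that acts faithfully on a connected manifold and is not a Lie group contains a copy $K$ of the $\ell$-adic integers for some prime $\ell$; see \cite{Par13}. Yang's theorem \cite{Yan60} gives $\dim(Z/K)\geq n+2$. On the other hand, take an Ahlfors $p$-regular metric $d_p$, quasisymmetric to $d$, with $p<n+2$ and with measure $\mu_p$. Using Haar measure, define the $K$-invariant metric
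\[d_K(x,y)=\Big(\int_Kd_p(kx,ky)^p\,dk\Big)^{1/p}.\]
The compact group $K$ is uniformly quasisymmetric. So, for covers of $Z$ by arbitrarily small $d_p$-balls $B$ with bounded overlap,
\[\sum_B(\diam_{d_K}B)^p\lesssim\int_K\sum_B\mu_p(kB)\,dk\lesssim1.\]
Thus $(Z,d_K)$ and its metric quotient $Z/K$ have Hausdorff dimension at most $p$, a contradiction.

In either case $G$ has a discrete cocompact subgroup $\Gamma_0$: a uniform lattice in the first case, and $G$ itself in the second. By Lemma \ref{identify} and Theorem \ref{groups}, $Z$ is quasisymmetrically equivalent to $\Sp^n$. Tukia's theorem, applied to $\Gamma$, completes the proof. \qed

\section{De-snowflaking and Entropy Rigidity}\label{coarse}

\subsection{Proof of Theorem \ref{snow}}

Put $\rho=d^{1/\e}$. We first show, by a chain argument of the kind used in \cite{BF06}, that $\rho^a$ is comparable to a metric for each $a\in(0,1)$. Fix $b\in(a,1)$. By \eqref{length} with $s=b/\e$, every chain satisfies
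\begin{equation}\label{maxchain}
\rho(x_0,x_l)^a\leq(Cl)^{a/b}\max_i\rho(x_{i-1},x_i)^a.
\end{equation}
Choose an integer $m\geq2$ with $(C(2m+1))^{a/b}\leq m$. We prove by induction on $l$ that
\begin{equation}\label{sumchain}
\rho(x_0,x_l)^a\leq m\Sigma,\qquad\text{where }\Sigma=\sum_i\rho(x_{i-1},x_i)^a.
\end{equation}
Cut the chain into at most $2m+1$ consecutive pieces, each of which is a single step or has sum at most $\Sigma/m$. By induction, the endpoints of each piece satisfy $\rho^a\leq\Sigma$. Then \eqref{maxchain}, applied to these endpoints, gives \eqref{sumchain}. The infimum of $\Sigma$ over chains is the desired metric.

These metrics are Ahlfors $n/a$-regular, so $\Cdim Z=n$. In case (a), Theorem \ref{mainthm} applies. For case (b), recall that porosity is a quasisymmetric invariant, and that a porous subset of an Ahlfors regular space has less than full Hausdorff dimension \cite[Chapter 5]{DS97}. A porous set therefore has Hausdorff dimension at most $(n-\eta)/a$ with respect to $\rho^a$, where $\eta>0$ does not depend on $a$. Taking $a$ close to $1$, we see that its topological dimension is less than $n$. So Lemma \ref{identify} and Theorem \ref{groups}(iv) apply.

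In both cases we may now assume that $Z=\Sp^n$, that $\Gamma$ acts by M\"obius maps, and that $d$ is quasisymmetric to the chordal metric. It remains to show that $\rho(x,y)\approx|x-y|$. From here on, balls are chordal. Let $\mu$ be the Hausdorff measure of $d$, and for $0<r\leq1$ put
\[J(x,r)=\frac{\mu(B(x,r))}{r^n}\approx\Big(\frac{\diam_\rho B(x,r)}r\Big)^n,\qquad S(r)=\int_{\Sp^n}J(x,r)^{1/n}\,dx.\]
Choose $g=g_{x,r}\in\Gamma$ that uniformly separates a triple in $B(x,r)$ with mutual distances $\approx r$. The action is strongly quasi-M\"obius for both metrics. By \cite[Lemma 3.1]{Kin15} and its proof, on $B(x,4r)$ the map $g$ scales chordal distances by $\approx1/r$ and scales $\rho$ by $\approx1/\diam_\rho B(x,r)$. Also, $gB(x,r)$ contains a ball of uniform radius. Hence
\begin{equation}\label{cocycle}
J(y,rr')\approx J(x,r)\,J(gy,r')\qquad\text{for }y\in B(x,r),\ r'\leq1.
\end{equation}
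Taking $n$-th roots, integrating, and summing over an $r$-net gives $S(rr')\lesssim S(r)S(r')$.

Suppose that $\mu$ is singular. Then $J(\cdot,r)^{1/n}\to0$ almost everywhere, and these functions are bounded in $L^n$. As $n\geq2$, it follows that $S(r)\to0$. By submultiplicativity, there is $\beta>0$ with $S(r)\lesssim r^\beta$ along a sequence $r\to0$. Take a chain of $\approx1/r$ steps, each smaller than $r$, between antipodal points. Averaging over rotations, we find such a chain with $\sum\rho(x_{i-1},x_i)\lesssim S(r)$. By H\"older's inequality,
\[\sum\rho(x_{i-1},x_i)^a\lesssim r^{a\beta-(1-a)}.\]
For $a$ close to $1$ this tends to $0$, contrary to \eqref{sumchain}.

So $\mu$ has a Lebesgue point $x$ of finite positive density. Fix $r'$ and let $r\to0$ in \eqref{cocycle}. We find that $J(\cdot,r')\approx1$ on $g_{x,r}B(x,r)$ for all small $r$, with constants independent of $r'$. Along a sequence $r\to0$, these sets contain a fixed ball $O$. Thus $J(y,r')\approx1$ for all $y\in O$ and $r'\leq1$. The action has no global fixed point and is therefore minimal \cite[Section 2]{BK05}. So finitely many translates of $O$ cover $\Sp^n$. Each element of $\Gamma$ is bi-Lipschitz for both metrics, and hence $J\approx1$ everywhere. This gives $\rho(x,y)\approx|x-y|$. \qed

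\subsection{Proof of Theorem \ref{entropy}}

We recall the terminology of \cite[Section 6]{Kin15}. An action is \emph{quasi-convex geometric} if it is isometric, properly discontinuous, and cocompact on a non-empty invariant quasi-convex set. Its growth rate is
\[e(\Gamma)=\limsup_{R\to\infty}R^{-1}\log\#(\Gamma p\cap B(p,R)).\]
A space is $\AC_u(\kappa)$ if there is $c$ such that the Gromov products along all chains satisfy
\[(x_0,x_l)_p\geq\min_i(x_{i-1},x_i)_p-(-\kappa)^{-1/2}\log l-c.\]
The word ``rough'' means up to a bounded additive error.

The orbit $\Gamma p$ is a visual hyperbolic space with boundary $\Lambda(\Gamma)$ \cite[Section 6.3]{Kin15}. By \cite[Theorem 1.5]{BF06}, the curvature hypothesis gives a visual metric $d_\e$ on $\Lambda(\Gamma)$ of each parameter $\e<1$. This metric is Ahlfors $e(\Gamma)/\e$-regular \cite{Coo93}, and $(\Lambda(\Gamma),d_\e)$ is quasisymmetric to $\bdry\Gamma$. Hence
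\[e(\Gamma)\geq\Cdim\bdry\Gamma\geq n.\]
Together with Theorem \ref{groups}, this also proves the last assertion, with $c=\Cdim\bdry\Gamma-n$.

Suppose that $e(\Gamma)=n$, and fix $\e<1$. For $s<1/\e$, the function $d_\e^s$ is comparable to the metric $d_{s\e}$. So \eqref{length} follows from the triangle inequality. The boundary action is strongly quasi-M\"obius, and it is properly discontinuous and cocompact on triples \cite[Section 6.2]{Kin15}. Theorem \ref{snow}(b) gives a homeomorphism $f\colon\Lambda(\Gamma)\to\Sp^n$, with
\[|f(x)-f(y)|\approx e^{-(x,y)_p},\]
that conjugates $\Gamma$ to the boundary action of a geometric action on $\Hy^{n+1}$. The inverse of any such map extends to a roughly equivariant rough isometry $\Hy^{n+1}\to\Gamma p$. This is the final step of \cite[Section 6.3]{Kin15}, and it uses no curvature assumption.

Conversely, a rough isometry $\Hy^{n+1}\to\Gamma p$ induces a bi-Lipschitz map from $(\Sp^n,|\cdot|^\e)$ onto $(\Lambda(\Gamma),d_\e)$. Comparing Hausdorff dimensions gives $e(\Gamma)=n$. \qed

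\begin{remark}\label{n=1}
The equality statement in Theorem \ref{entropy} is false for $n=1$, even for $\AC_u(-1)$ spaces. Let $X$ be the universal cover of a closed surface of non-constant negative curvature, scaled to have entropy $1$, and let $\Gamma$ be the deck group. With a visual metric $d_\e$, the circle $\bdry X$ is Ahlfors $1/\e$-regular and satisfies (C1). So some arc from $x$ to $y$ has diameter $\lesssim d_\e(x,y)$, and both arcs contain a ball of radius $\gtrsim d_\e(x,y)$. The smaller of the Hausdorff measures of the two arcs is therefore a metric comparable to $d_\e^{1/\e}\approx e^{-(x,y)_p}$. By \cite[Theorem 1.5]{BF06}, $X$ is $\AC_u(-1)$.

However, a roughly equivariant rough isometry $\Hy^2\to X$ would preserve translation lengths. The surface would then have the marked length spectrum of a hyperbolic surface, contrary to Otal's theorem \cite{Ota90}. The same example shows that the bi-Lipschitz conjugacy in Theorems \ref{Kin} and \ref{snow} fails for $n=1$.
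\end{remark}

\end{document}
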